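\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert #1\Vert}
\newcommand{\brk}[1]{\langle #1\rangle}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\lmb}{\lambda}
\newcommand{\tht}{\theta}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\bfB}{\mathbf{B}}
\newcommand{\bfU}{\mathbf{U}}
\newcommand{\bgB}{\mathring{\mathbf{B}}}
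\newcommand{\ou}{\overline{\mathbf{u}}}
\newcommand{\oB}{\overline{\mathbf{B}}}
\newcommand{\oU}{\overline{\mathbf{U}}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}

\begin{document}

\title[Generic nonexistence for Hall- and electron-MHD]{Generic nonexistence for the Hall and electron magnetohydrodynamic equations without resistivity on the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jeong and Oh proved that for each $s>7/2$, the Hall- and electron-magnetohydrodynamic (MHD) equations without resistivity on $\bbR^3$ have initial data in $H^s$ with no solution in $L^\infty_tH^s$. We extend this to every $s>0$, with compactly supported data for both systems, and show that it holds for a residual set of data. We also prove that a generic $C^\infty$ magnetic field supported in a ball has no solution in $L^\infty_tH^2$, and none with second derivatives in $L^p_{t,x}$ for any $p>1$. These statements concern weak solutions obeying the energy inequality, which is automatic when the velocity and the magnetic field are bounded in $H^{5/6}$ and $H^{7/6}$, respectively. The main new ingredient is an instability mechanism based on closed magnetic field lines that mix and then unmix the cross section of a flux tube.
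\end{abstract}

\maketitle

\section{Introduction}

\subsection{The systems}
We study the initial value problem on $\bbR^3$ for the incompressible \emph{Hall-MHD} system
\begin{equation}\tag{Hall-MHD}\label{eq:hall}
\left\{\begin{aligned}
&\rd_t\bfu+\bfu\cdot\nb\bfu+\nb\mathbf p-\nu\Delta\bfu=(\nb\times\bfB)\times\bfB,\\
&\rd_t\bfB-\nb\times(\bfu\times\bfB)+\nb\times((\nb\times\bfB)\times\bfB)=0,\\
&\nb\cdot\bfu=\nb\cdot\bfB=0,
\end{aligned}\right.
\end{equation}
and for the \emph{electron-MHD} system, in which the ions are at rest:
\begin{equation}\tag{E-MHD}\label{eq:emhd}
\rd_t\bfB+\nb\times((\nb\times\bfB)\times\bfB)=0,\qquad \nb\cdot\bfB=0.
\end{equation}
The unknowns are the plasma velocity $\bfu$, the pressure $\mathbf p$ and the magnetic field $\bfB$, and $\nu\ge0$ is the viscosity. The Hall term $\nb\times((\nb\times\bfB)\times\bfB)$, which goes back to Lighthill \cite{Light}, is quasilinear and of second order. In the presence of resistivity, \eqref{eq:hall} is locally wellposed \cite{CDL}. Without it, Jeong and Oh \cite{JO1,JO2} showed that both systems are strongly illposed in $H^s$ for $s>7/2$.

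Their theorem leaves open whether nonexistence persists for $s\le 7/2$, whether it can occur for infinitely smooth data, and whether the data for \eqref{eq:hall} can have compact support. We answer these questions as follows. A weak solution is called \emph{admissible} if it obeys the energy inequality.

\begin{theorem}[Nonexistence, simple version]\label{thm:simple}
Let $s>0$ and $\eps>0$.
\begin{enumerate}
\item There is a compactly supported divergence-free $\bfB_0\in H^s(\bbR^3)$ with $\nrm{\bfB_0}_{H^s}<\eps$ such that, for every $\delta>0$, neither \eqref{eq:emhd} with data $\bfB_0$ nor \eqref{eq:hall} with data $(0,\bfB_0)$ and any $\nu\ge0$ has an admissible weak solution with $\bfB\in L^\infty_t([0,\delta];H^s)$.
\item There is a divergence-free $\bfB_0\in C_c^\infty(\bbR^3)$ with $\nrm{\bfB_0}_{H^s}<\eps$ for which the same conclusion holds with $L^\infty_t([0,\delta];H^2)$ in place of $L^\infty_t([0,\delta];H^s)$.
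\end{enumerate}
\end{theorem}

Every weak solution with $\bfB\in L^\infty_tH^{7/6}$ (and $\bfu\in L^\infty_tH^{5/6}$ in the case of \eqref{eq:hall}) is admissible; see Proposition~\ref{prop:energy}. Hence part (1) with $s\ge7/6$ and part (2) exclude \emph{all} solutions with $\bfB$, or $(\bfu,\bfB)$, in the stated space.

In {\bf Section~\ref{subsec:solutions}} we fix the notion of solution, and in {\bf Section~\ref{subsec:review}} we review earlier work. The full results are stated in {\bf Section~\ref{subsec:main}}, and their proofs are outlined in {\bf Section~\ref{subsec:ideas}}. Notation is collected in {\bf Section~\ref{subsec:notation}}.

\subsection{Energy identities and the notion of solution}\label{subsec:solutions}
Write $\bfU=(\bfu,\bfB)$ and $H^\infty=\bigcap_m H^m(\bbR^3)$, and let $\bbP$ be the Leray projection. Then \eqref{eq:hall} reads $\rd_t\bfU=\calF(\bfU)$, where
\[
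\calF(\bfU)=\calN(\bfU)+(\nu\Delta\bfu,0),\qquad
\calN(\bfU)=\Big(\bbP(\bfB\cdot\nb\bfB-\bfu\cdot\nb\bfu),\ \nb\times\big((\bfu-\nb\times\bfB)\times\bfB\big)\Big).
\]
For a test pair $\Psi=(\varphi,\phi)\in H^\infty$ with $\nb\cdot\varphi=0$, set
\[
Q(\bfU;\Psi)=\brk{\bfu\otimes\bfu-\bfB\otimes\bfB,\nb\varphi}+\brk{\bfu\times\bfB,\nb\times\phi}+\brk{\bfB\otimes\bfB,\nb(\nb\times\phi)}.
\]
This is a bounded quadratic form in $\bfU\in L^2$:
\begin{equation}\label{eq:Q-bound}
|Q(\bfU;\Psi)|\lesssim\nrm{\bfU}_{L^2}^2\nrm{\Psi}_*,\qquad \nrm{\Psi}_*:=\nrm{\nb\varphi}_{L^\infty}+\nrm{\nb\times\phi}_{W^{1,\infty}}.
\end{equation}
For divergence-free $\bfU\in H^\infty$, integration by parts gives
\begin{equation}\label{eq:Q-cancel}
\brk{\calN(\bfU),\Psi}=Q(\bfU;\Psi),\qquad Q(\bfU;\bfU)=0.
\end{equation}

A \emph{weak solution} on $[0,\delta]$ is a weakly continuous map $\bfU:[0,\delta]\to L^2$, with divergence-free values, such that
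\begin{equation}\label{eq:weak}
\brk{\bfU,\Psi}\Big|_0^t=\int_0^t\Big(\brk{\bfU,\rd_t\Psi}+\nu\brk{\bfu,\Delta\varphi}+Q(\bfU;\Psi)\Big)\ud t'
\end{equation}
for all $t\in[0,\delta]$ and all $\Psi\in C^1([0,\delta];H^\infty)$ with $\nb\cdot\varphi=0$. By density, every distributional solution in $L^\infty_tL^2$ is a weak solution after modification on a null set of times. A weak solution is \emph{admissible} if
\begin{equation}\label{eq:admissible}
\nrm{\bfU(t)}_{L^2}^2+2\nu\int_0^t\nrm{\nb\bfu}_{L^2}^2\ud t'\le\nrm{\bfU(0)}_{L^2}^2\qquad\text{for all }t\in[0,\delta],
\end{equation}
the integral being omitted when $\nu=0$. We treat \eqref{eq:emhd} at the same time, by setting $\bfu=\varphi=0$ and $\nu=0$ and deleting the first components of $\calN$ and $\calF$.

\begin{proposition}\label{prop:energy}
A weak solution in $L^\infty_t([0,\delta];H^{5/6}\times H^{7/6})$ satisfies \eqref{eq:admissible} with equality.
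\end{proposition}

Criteria of this Onsager type are known; see \cite{DS,DL}. We include the short proof in Section~\ref{subsec:energy}.

\subsection{Earlier illposedness results}\label{subsec:review}
Chae and Weng \cite{CW} observed that the ansatz $\bfB=\Pi(t,r,z)\rd_\tht$ reduces \eqref{eq:emhd} to Burgers' equation, and they proved singularity formation for axisymmetric solutions to \eqref{eq:hall}. Jeong and Oh \cite{JO1} found the mechanism of \emph{degenerate dispersion}, in which a wave packet approaching a surface of zeros of $\bfB$ gains frequency exponentially fast. They used it to prove nonexistence on domains with a periodic direction, and later on the whole space.

\begin{letterthm}[{Jeong--Oh \cite[Theorem C*]{JO2}}]\label{thm:JO}
Let $s>7/2$. There are arbitrarily small compactly supported data in $H^s(\bbR^3)$ for which \eqref{eq:emhd} has no solution in $L^\infty_t([0,\delta];H^s)$ for any $\delta>0$. There are arbitrarily small data $(0,\bfB_0)$ with $\bfB_0\in H^s(\bbR^3)$ for which \eqref{eq:hall} has no solution in $L^\infty_t([0,\delta];H^{s-1}\times H^s)$ for any $\delta>0$.
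\end{letterthm}

The data for \eqref{eq:hall} in \cite{JO2} have unbounded support, because the pressure couples the infinitely many pieces from which they are built. For that system, \cite[Theorem B*]{JO2} proves unboundedness of the solution map from $H^s$ to $H^{s_0}$, $s_0>7/2$, only when $s<(1+\alpha_0)s_0$ for a certain constant $\alpha_0>0$. In the opposite direction, \eqref{eq:emhd} is locally wellposed for nonvanishing, asymptotically uniform, nontrapping fields \cite{JO3}.

Below $7/2$, the results we know of establish norm inflation within a symmetry class. Dai \cite{Dai} treats the $2\frac12$-dimensional \eqref{eq:emhd} at regularities corresponding to $\bfB\in H^s$ with $0<s<3$, and Yang and Zhu \cite{YZ} allow fractional resistivity in part of this range. Zhu \cite{Zhu} constructs axisymmetric solutions to \eqref{eq:hall} on $\bbR^3$ with norm inflation in $H^{s-1}\times H^s$ for $1<s<7/2$, and notes that $s=7/2$ remains open. These works do not prove nonexistence.

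\subsection{Main results}\label{subsec:main}
Our first result is norm inflation near any smooth field that vanishes on a ball. It applies to all admissible solutions, and it survives small $L^2$ perturbations of the data.

\begin{letterthm}[Norm inflation]\label{thm:inflation}
Let $s>0$ and $M\ge1$. Let $\bfu_*,\bfB_*\in H^\infty$ be divergence-free, and suppose that $\bfB_*$ vanishes on an open ball $K$. Let $\nrm{\bfB}_{\calX}$ be one of the following quantities:
\begin{enumerate}
\item $\nrm{\bfB}_{L^\infty_t([0,1/M];H^\sigma)}$, where $\sigma=s$ if $s\le1$, and $\sigma>\frac{2s}{s+1}$ if $s>1$;
\item $\nrm{\nb^2\bfB}_{L^p([0,1/M]\times K)}$, where $p>1$.
\end{enumerate}
Then there are a divergence-free $\bfB'\in C_c^\infty(K)$ with $\nrm{\bfB'}_{H^s}<1/M$ and a number $\eps_0>0$ with the following property. Every admissible weak solution on $[0,1/M]$ to \eqref{eq:hall} with $0\le\nu\le M$ and
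\[
\nrm{\bfU(0)-(\bfu_*,\bfB_*+\bfB')}_{L^2}\le\eps_0
\]
satisfies $\nrm{\bfB}_{\calX}>M$ (possibly $=\infty$). The same holds for \eqref{eq:emhd}, with the velocity omitted.
\end{letterthm}

For a nonempty open set $\Omega\subseteq\bbR^3$ and $0<s\le\infty$, let $\calH^s(\Omega)$ be the closure in $H^s(\bbR^3)$ of the divergence-free fields in $C_c^\infty(\Omega)$. This is a Hilbert space for $s<\infty$ and a Fr\'echet space for $s=\infty$. Its elements are supported in $\overline\Omega$, and $\calH^s(\bbR^3)$ consists of all divergence-free fields in $H^s$.

\begin{letterthm}[Generic nonexistence]\label{thm:generic}
Let $0<s\le\infty$, let $\Omega\subseteq\bbR^3$ be nonempty and open, and let $\bfu_0\in H^\infty$ be divergence-free. All $\bfB_0$ in a residual (in particular, dense) subset of $\calH^s(\Omega)$ have the following property. Let $\delta>0$, and let $\bfB$ be the magnetic field of an admissible weak solution on $[0,\delta]$, either to \eqref{eq:emhd} with data $\bfB_0$ or to \eqref{eq:hall} with data $(\bfu_0,\bfB_0)$ and some $\nu\ge0$. Then:
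\begin{enumerate}
\item if $s\le1$, then $\bfB\notin L^\infty_t([0,\delta];H^s)$;
\item if $1<s<\infty$, then $\bfB\notin L^\infty_t([0,\delta];H^\sigma)$ for every $\sigma>\frac{2s}{s+1}$;
\item in all cases, including $s=\infty$, $\nb^2\bfB\notin L^p([0,\delta]\times\Omega)$ for every $p>1$.
\end{enumerate}
\end{letterthm}

Since $\frac{2s}{s+1}<s$ for $s>1$, Theorem~\ref{thm:simple} follows by taking $\Omega$ to be a ball and $\bfu_0=0$.

\begin{remark}[Comparison with earlier results]
By Proposition~\ref{prop:energy}, Theorem~\ref{thm:generic} contains Theorem~\ref{thm:JO}. Near the trivial solution, Theorem~\ref{thm:inflation} shows that there is no bounded solution map from $H^s$ to $L^\infty_tH^{s_0}$ for any $s$ and any $s_0\ge2$. This removes the restriction $s<(1+\alpha_0)s_0$. Unlike the results of \cite{Dai,YZ,Zhu}, Theorem~\ref{thm:inflation} does not assert that a solution exists. Some smooth data do have smooth local solutions, for example those of the form $\Pi_0(r,z)\rd_\tht$, so ``residual'' cannot be replaced by ``all'' in Theorem~\ref{thm:generic}.
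\end{remark}

\begin{remark}[What is not proved]
We do not know whether admissibility can be dropped below the regularity of Proposition~\ref{prop:energy}, where convex integration produces nonunique weak solutions in sufficiently rough classes \cite{Dai2}. Nor do we know whether the exponents $\frac{2s}{s+1}$ and $2$ are optimal. In particular, we do not decide whether every smooth datum has an admissible weak solution in $L^\infty_tH^\sigma$ for some $0\le\sigma<2$.
\end{remark}

\subsection{Ideas of the proof}\label{subsec:ideas}
This subsection is informal and is not used in the proofs.

\subsubsection{Formal backgrounds and Baire's theorem}
The instability acts on a time scale $T\ll1$. On this scale, a Taylor polynomial in $t$ solves the equations up to an error $O(T^q)$, with $q$ as large as we like. The relative energy inequality keeps every admissible solution close in $L^2$ to this polynomial. Thus we may perturb an arbitrary smooth datum, whether or not it has a solution. Baire's theorem then replaces the gluing of infinitely many unstable pieces, and the nonlocality of the pressure causes no difficulty. See \cite{ST} for a use of Baire's theorem in the illposedness theory of wave equations.

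\subsubsection{Generalized energy estimate}
As in \cite{JO1,JO2}, we detect growth by pairing the perturbation $b$ with well-chosen test fields. We do so in the frame moving with the background electron velocity $\bfu-\nb\times\bfB$. In that frame the background magnetic field $\bgB$ is frozen, and $b$ is governed to leading order by the antisymmetric operator
\[
\mathcal L\phi=\nb\times(\bgB\times(\nb\times\phi)).
\]
The pairing of $b$ with the kernel of $\mathcal L$ is nearly conserved, and its pairing with the range of $\mathcal L$ has small time average.

\subsubsection{Closed field lines and mixing}
Suppose that in a solid torus all field lines of $\bgB$ close up, and $\bgB\cdot\nb\tht$ is constant. If $\rho$ is constant along field lines, then $\phi_0=\rho\nb\tht$ lies in the kernel of $\mathcal L$. If moreover $\rho$ oscillates rapidly and $\chi(\tht)$ has mean one, then $(1-\chi)\phi_0$ is close to the range of $\mathcal L$. The condition on the mean is the classical solvability condition for a magnetic differential equation on closed lines \cite{New}. It follows that a perturbation which initially correlates with $\phi_0$ in one sector of the torus must soon correlate with it in every other sector.

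We arrange that the field lines first mix the cross section by alternating sinusoidal shears, a standard device in mixing theory \cite{Pie}, and then unmix it. Then $\rho$ has frequency $\lmb$ in one sector and frequency $N\gg\lmb$ in another. A perturbation of size $\eps\approx\lmb^{-s}$ is carried from frequency $\lmb$ to frequency $N$ in time $T\approx\lmb^{-1}$. The quadratic terms are negligible when $\eps N^2T\ll1$, and this allows $N\approx\lmb^{(s+1)/2}$. The resulting $H^\sigma$ norm $\eps N^\sigma$ is large when $\sigma>\frac{2s}{s+1}$. No WKB expansion is needed, and the instability takes place where $\bgB$ does not vanish.

\subsubsection{Low regularity}
For $s\le1$ we use exact solutions from the Burgers reduction. Translating each cylinder $\{r=\mathrm{const}\}$ in $z$ by a rapidly oscillating amount, in the spirit of the shear flows of DiPerna and Majda \cite{DM}, converts growth of $\nrm{\rd_z\bfB}_{L^2}$ into growth of $\nrm{\bfB}_{\dot H^s}$ for arbitrarily small $s>0$.

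\subsection{Notation, conventions and vector calculus identities}\label{subsec:notation}
The notation $X\lesssim Y$ means $|X|\le CY$, and $O_{L^2}(Y)$ denotes a function with $L^2$ norm $\lesssim Y$. The pairing $\brk{f,g}=\int_{\bbR^3}f\cdot g\ud x$ is bilinear, also for complex-valued functions. We put $\bbT=\bbR/2\pi\bbZ$. In cylindrical coordinates $(r,\tht,z)$, the vector field $\rd_\tht$ is $(-x_2,x_1,0)$, so that $\nb\tht=r^{-2}\rd_\tht$. The bracket of two vector fields is $[X,Y]=X\cdot\nb Y-Y\cdot\nb X$. We use
\begin{align}
(\nb\times X)\times Y&=Y\cdot\nb X-\textstyle\sum_lY^l\nb X^l,\label{eq:cross-curl}\\
\nb\times(X\times Y)&=-[X,Y]\qquad\text{if }\nb\cdot X=\nb\cdot Y=0.\label{eq:curl-cross}
\end{align}
For a volume-preserving diffeomorphism $\Phi$ with $\det D\Phi=1$, the pullback $\Phi^*X=(D\Phi)^{-1}(X\circ\Phi)$ commutes with brackets and with triple products, and it preserves the divergence-free condition. By weak continuity, the $L^\infty_tH^\sigma$ norm of a weak solution bounds its $H^\sigma$ norm at every time.

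\subsection*{Organization of the paper}
{\bf Section~\ref{sec:prelim}} contains the energy estimates for weak solutions. Theorem~\ref{thm:inflation} is proved for $s>1$ in {\bf Section~\ref{sec:high}} and for $s\le1$ in {\bf Section~\ref{sec:low}}. Theorem~\ref{thm:generic} is deduced in {\bf Section~\ref{sec:nonexist}}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Energy identity for weak solutions}\label{subsec:energy}
\begin{proof}[Proof of Proposition~\ref{prop:energy}]
We follow Constantin, E and Titi \cite{CET}. Let $S_\ell$ be convolution with an even mollifier $m_\ell$ supported in $\{|y|\le\ell\}$. By \eqref{eq:weak}, $S_\ell\bfU$ is Lipschitz in time with values in $L^2$. Using also \eqref{eq:Q-cancel}, we get
\begin{equation}\label{eq:mollified}
\frac12\nrm{S_\ell\bfU}_{L^2}^2\Big|_0^t+\nu\int_0^t\nrm{\nb S_\ell\bfu}_{L^2}^2\ud t'=\int_0^t\big(Q(\bfU;S_\ell^2\bfU)-Q(S_\ell\bfU;S_\ell\bfU)\big)\ud t'.
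\end{equation}
The last integrand is a linear combination of terms $\brk{S_\ell(fg)-S_\ell f\,S_\ell g,\rd^iS_\ell h}$, where $\rd^i$ is a derivative of order $i$. Either $i=1$ and $f,g,h$ are components of $\bfU$, or $i=2$ and they are components of $\bfB$. Put $\delta_yf=f(\cdot-y)-f$ and $\omega_f(\ell)=\sup_{|y|\le\ell}\nrm{\delta_yf}_{L^3}$. Since
\[
S_\ell(fg)-S_\ell f\,S_\ell g=\int m_\ell(y)\,\delta_yf\,\delta_yg\ud y-(f-S_\ell f)(g-S_\ell g),
\]
each such term is $\lesssim\ell^{-i}\omega_f(\ell)\omega_g(\ell)\omega_h(\ell)$. For $0<\alpha<1$ and $f\in H^{1/2+\alpha}$, the embedding $\dot H^{1/2}\subset L^3$ and Plancherel's theorem show that $\ell^{-\alpha}\omega_f(\ell)$ is $\lesssim\nrm{f}_{H^{1/2+\alpha}}$ and tends to $0$ with $\ell$. We apply this with $\alpha=i/3$. By dominated convergence, the right side of \eqref{eq:mollified} tends to $0$. If $\nu>0$, it follows that $\nb\bfu\in L^2_tL^2$. Letting $\ell\to0$ in \eqref{eq:mollified} gives the claim.
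\end{proof}

\subsection{Weak--strong stability}
The next lemma is the usual relative energy estimate; compare \cite{DS,DKL} for the resistive systems.

\begin{lemma}\label{lem:stability}
Let $\bfU$ be an admissible weak solution on $[0,T]$. Let $\oU=(\ou,\oB)\in C^1([0,T];H^\infty)$ be divergence-free, and put $R=\rd_t\oU-\calF(\oU)$. Then, with an absolute constant $C$,
\[
\sup_{[0,T]}\nrm{\bfU-\oU}_{L^2}\le\Big(\nrm{\bfU(0)-\oU(0)}_{L^2}+\int_0^T\nrm{R}_{L^2}\ud t\Big)\exp\Big(C\int_0^T\nrm{\oU}_*\ud t\Big).
\]
\end{lemma}

\begin{proof}
For divergence-free $W\in H^\infty$, the polynomial $\tau\mapsto Q(\oU+\tau W;\oU+\tau W)$ vanishes identically by \eqref{eq:Q-cancel}. Its linear coefficient is $Q(\oU+W;\oU)-Q(W;\oU)+\brk{\calN(\oU),W}$, which is therefore zero. By density this remains true for divergence-free $W\in L^2$. Taking $W=\bfU-\oU$ and using $\brk{\calN(\oU),\oU}=0$, we obtain
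\[
Q(\bfU;\oU)+\brk{\calN(\oU),\bfU}=Q(W;\oU).
\]
Hence \eqref{eq:weak} with $\Psi=\oU$ gives
\[
\brk{\bfU,\oU}\Big|_0^t=\int_0^t\big(Q(W;\oU)+\brk{\bfU,R}-2\nu\brk{\nb\bfu,\nb\ou}\big)\ud t'.
\]
We combine this with \eqref{eq:admissible} and with $\frac12\frac{\mathrm d}{\mathrm dt}\nrm{\oU}_{L^2}^2=\brk{\oU,R}-\nu\nrm{\nb\ou}_{L^2}^2$. The viscous terms add up to $-\nu\nrm{\nb(\bfu-\ou)}_{L^2}^2\le0$, so
\[
\frac12\nrm{W}_{L^2}^2\Big|_0^t\le-\int_0^t\big(Q(W;\oU)+\brk{W,R}\big)\ud t'.
\]
The lemma now follows from \eqref{eq:Q-bound} and Gr\"onwall's inequality.
\end{proof}

\subsection{Approximate backgrounds}\label{subsec:background}
Fix an integer $q\ge1$ and let $m=2q+6$. Let $\bfU_0=(\bfu_*,\bgB)\in H^\infty$ be divergence-free, with $\nrm{\bfU_0}_{H^m}+\nu\le E$. In the rest of this section, implicit constants depend only on $q$ and $E$.

Define $\bfU_1,\dots,\bfU_q$ recursively, by letting $(i+1)\bfU_{i+1}$ be the coefficient of $t^i$ in $\calF(\sum_{l\le i}t^l\bfU_l)$. Put
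\[
\oU=(\ou,\oB)=\sum_{i=0}^qt^i\bfU_i,\qquad R=(R_u,R_B)=\rd_t\oU-\calF(\oU).
\]
Then $\oU$ is divergence-free and lies in $H^\infty$, and $R$ is a polynomial in $t$ divisible by $t^q$. For $l\ge2$, the map $\calF$ is the sum of a bounded linear and a bounded quadratic map from $H^{l+2}$ to $H^l$. Therefore
\begin{equation}\label{eq:taylor}
\nrm{\oU(t)}_{H^6}\lesssim1,\qquad\nrm{R(t)}_{H^4}\lesssim t^q\qquad(0\le t\le1).
\end{equation}
Let $\Phi_t$ be the flow of the divergence-free field $v=\ou-\nb\times\oB$. By \eqref{eq:taylor}, $\nrm{\Phi_t-\mathrm{id}}_{W^{2,\infty}}\lesssim t$, and the same holds for $\Phi_t^{-1}$. By \eqref{eq:curl-cross} we have $\rd_t\oB+[v,\oB]=R_B$, that is, $\rd_t(\Phi_t^*\oB)=\Phi_t^*R_B$. Thus
\begin{equation}\label{eq:frozen}
\nrm{\Phi_t^*\oB(t)-\bgB}_{H^1}\lesssim t^{q+1}\qquad(0\le t\le1).
\end{equation}

\subsection{Generalized energy estimate}
\begin{proposition}\label{prop:gee}
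In the setting of Section~\ref{subsec:background}, let $0<T\le1$ and $T^q\le\eps$. Let $\bfU$ be an admissible weak solution on $[0,T]$ with $\nrm{\bfU(0)-\bfU_0}_{L^2}\le E\eps$. Put $(w,b)=\bfU-\oU$ and $\beta(t)=\Phi_t^*b(t)$. Then $\beta$ is divergence-free, and
\begin{equation}\label{eq:L2}
\nrm{w(t)}_{L^2}+\nrm{b(t)}_{L^2}+\nrm{\beta(t)}_{L^2}\lesssim\eps\qquad(0\le t\le T).
\end{equation}
Moreover, for every time-independent $\phi\in H^\infty$, with $j=\nb\times\phi$, and every $t\in[0,T]$,
\begin{multline}\label{eq:gee}
\Big|\brk{\beta(t)-\beta(0),\phi}-\int_0^t\brk{\beta,[\bgB,j]}\ud t'\Big|\\
\lesssim\eps T\Big(T\nrm{[\bgB,j]}_{L^2}+\nrm{\bbP(\bgB\times j)}_{L^2}+\eps\nrm{j}_{W^{1,\infty}}+\nrm{\phi}_{L^2}\Big).
\end{multline}
\end{proposition}

\begin{proof}
The bound \eqref{eq:L2} follows from Lemma~\ref{lem:stability} and \eqref{eq:taylor}. To prove \eqref{eq:gee}, we transport $\phi$ as a one-form. Define $\phi^t$ by $\phi^t\circ\Phi_t=(D\Phi_t)^{-\top}\phi$, and let $j^t=\nb\times\phi^t$. Then $\phi^t\in C^1([0,T];H^\infty)$, and by \eqref{eq:cross-curl},
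\begin{equation}\label{eq:transport}
\brk{b,\phi^t}=\brk{\beta,\phi},\qquad\Phi_t^*j^t=j,\qquad\rd_t\phi^t=-j^t\times v-\nb(v\cdot\phi^t).
\end{equation}
We use \eqref{eq:weak} with $\Psi=(0,\phi^t)$ and subtract the corresponding identity for $\oU$. For almost every $t$,
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\brk{b,\phi^t}={}&\brk{b,\rd_t\phi^t}+\brk{\ou\times b,j^t}+\brk{b\otimes\oB+\oB\otimes b,\nb j^t}\\
&+\brk{w,\oB\times j^t}+\brk{w\times b,j^t}+\brk{b\otimes b,\nb j^t}-\brk{R_B,\phi^t}.
\end{align*}
If $b$ is smooth and divergence-free, then \eqref{eq:cross-curl} and \eqref{eq:curl-cross} give
\begin{align*}
\brk{b\otimes\oB+\oB\otimes b,\nb j^t}&=-\brk{(\nb\times b)\times\oB+(\nb\times\oB)\times b,j^t}\\
&=\brk{b,[\oB,j^t]}-\brk{(\nb\times\oB)\times b,j^t}.
\end{align*}
The equality of the first and last expressions extends to divergence-free $b\in L^2$ by density. By \eqref{eq:transport}, $\brk{b,\rd_t\phi^t}=-\brk{v\times b,j^t}$. The transport terms therefore cancel, and
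\[
\frac{\mathrm d}{\mathrm dt}\brk{\beta,\phi}=\brk{b,[\oB,j^t]}+\brk{w,\oB\times j^t}+O\big(\eps^2\nrm{j}_{W^{1,\infty}}+\eps\nrm{\phi}_{L^2}\big).
\]
Here we used \eqref{eq:L2}, \eqref{eq:taylor} and $T^q\le\eps$. Changing variables,
\[
\brk{b,[\oB,j^t]}=\brk{D\Phi_t\,\beta,\ D\Phi_t\,[\Phi_t^*\oB,j]},\qquad
\brk{w,\oB\times j^t}=\brk{\Phi_t^*w,\ (\Phi_t^*\oB)\times j}.
\]
By \eqref{eq:frozen}, replacing $\Phi_t^*\oB$ by $\bgB$ in these expressions costs $O(\eps^2\nrm{j}_{W^{1,\infty}})$. Replacing $D\Phi_t$ by the identity then costs $O(\eps T\nrm{[\bgB,j]}_{L^2})$. Finally, $\Phi_t^*w$ is divergence-free, so $|\brk{\Phi_t^*w,\bgB\times j}|\lesssim\eps\nrm{\bbP(\bgB\times j)}_{L^2}$. Integration in time gives \eqref{eq:gee}.
\end{proof}

\section{Norm inflation for \texorpdfstring{$s>1$}{s>1}}\label{sec:high}

In this section we prove Theorem~\ref{thm:inflation} for $s>1$. This also gives case (2) for $s\le1$, since smallness in $H^2$ implies smallness in $H^s$. In case (1) we may assume that $\frac{2s}{s+1}<\sigma\le2$; in particular $\sigma>1$. After a translation, $K$ is centered at the origin.

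\subsection{Choice of parameters}
Let $q=\lceil2s\rceil+2$ and $m=2q+6$. Fix an integer $n\ge1$ so large that $d:=(2n+2m+1)/(s-1)$ satisfies $d\ge4m+2$ and
\begin{equation}\label{eq:d}
d\Big(\frac{\sigma(s+1)}2-s\Big)>2m+2\quad\text{in case (1)},\qquad d\Big(1-\frac1p\Big)>2\quad\text{in case (2)}.
\end{equation}
The only remaining parameter is a large number $A$. From now on, implicit constants may depend on $s,\sigma,p,n,M,K,\bfu_*,\bfB_*$ and on the fixed cutoff functions below. They do not depend on $A$, on $\nu\in[0,M]$, or on the solution. Limits are taken as $A\to\infty$. Put
\[
\lmb=A^d,\qquad N=\lmb A^n,\qquad\kappa=A^{-2m},\qquad T=\frac{A}{\kappa\lmb},\qquad\eps=\frac1{A\lmb^s},\qquad\gamma=\frac{\sqrt{\log\lmb}}{\lmb}.
\]
Then $\lmb\ge A^2$, $T\le\lmb^{-1/2}$ and $T^q\le\eps$. Moreover,
\begin{equation}\label{eq:small}
\eps N^2T=A^{-1},\qquad\frac{\eps N}{\kappa}=A^{-n-2},\qquad\frac{\gamma}{\kappa T}=\frac{\sqrt{\log\lmb}}{A}\to0.
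\end{equation}
The first identity says that $N^2=\lmb^{s+1}A^{-2m-1}$. Hence \eqref{eq:d} gives, in cases (1) and (2) respectively,
\begin{equation}\label{eq:large}
\eps N^\sigma\ge A^{-2m-2}\lmb^{\frac{\sigma(s+1)}2-s}\to\infty,\qquad\eps N^2T^{1/p}\ge A^{-1}\lmb^{\frac12(1-\frac1p)}\to\infty.
\end{equation}

\subsection{The flux tube}
We use the coordinates $(\tht,y)$ with $y=(y_1,y_2)=(r^2/2,z)$, in which Lebesgue measure is $\mathrm dy\,\mathrm d\tht$. Fix open discs $D_0\Subset D_1\Subset D_2\Subset\{y_1>0\}$ of diameter at most $1$, such that the solid torus $\calT=\{y\in D_2\}$ has closure in $K$. On $\calT$, Sobolev norms in the coordinates $(\tht,y)$ are equivalent to the Cartesian ones.

For $1\le i\le n$, define shear fields on $\bbR^2_y$ and their flows by
\[
X_i(y)=\begin{cases}A^{-1}\sin(A^2y_2)\,e_1,&i\text{ odd},\\ A^{-1}\sin(A^2y_1)\,e_2,&i\text{ even},\end{cases}\qquad F_i^\tau(y)=y+\tau X_i(y),\qquad F_i=F_i^1.
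\]
Fix $\tau_1,\dots,\tau_n\in C^\infty(\bbT;[0,1])$ such that $\tau_i=1$ near the support of $\tau_{i+1}$, $\tau_1=0$ on an open arc $I_0$, and $\tau_n=1$ on an open arc $I_1$. Set
\[
Y(\tht,\cdot)=F_1^{\tau_1(\tht)}\circ\dots\circ F_n^{\tau_n(\tht)},\qquad V=-\sum_{i=1}^n\tau_i'(\tht)X_i(y),\qquad Z=\rd_\tht+V^1\rd_{y_1}+V^2\rd_{y_2}.
\]
Each $Y(\tht,\cdot)$ is an area-preserving diffeomorphism of $\bbR^2$. It is the identity for $\tht\in I_0$, and it equals $F_1\circ\dots\circ F_n$ for $\tht\in I_1$. The field $Z$ is divergence-free, and
\begin{equation}\label{eq:Z}
Z\cdot\nb\tht=1,\qquad Z\cdot\nb Y=0.
\end{equation}
The second identity is clear at any $\tht$ where all the $\tau_i'$ vanish. If $\tau_i'(\tht)\ne0$, then near $\tht$ we have $\tau_l=1$ for $l<i$ and $\tau_l=0$ for $l>i$. The identity then follows from $\rd_\tau F_i^\tau=X_i=X_i\cdot\nb_yF_i^\tau$.

Each map $(\tht,y)\mapsto(\tht,F_i^{\tau_i(\tht)}(y))$ has first derivatives $O(A)$ and second derivatives $O(A^3)$. By the chain rule and induction on the number of factors,
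\begin{equation}\label{eq:Y}
|Y-y|+|V|\lesssim A^{-1},\qquad|\nb_{\tht,y}Y|\lesssim A^n,\qquad|\nb_{\tht,y}^2Y|\lesssim A^{2n+1}.
\end{equation}

We next cut off $Z$. We have $V=(-\rd_{y_2}H,\rd_{y_1}H)$, where $H$ is a sum of terms $\pm\tau_i'(\tht)A^{-3}\cos(A^2y_l)$. Fix $\zeta\in C_c^\infty(D_2)$ with $\zeta=1$ on $D_1$, and let
\[
G=\zeta\rd_\tht-\rd_{y_2}(\zeta H)\rd_{y_1}+\rd_{y_1}(\zeta H)\rd_{y_2},\qquad\bgB=\bfB_*+\kappa G.
\]
Then $G\in C_c^\infty(\calT)$ is divergence-free, and $\nrm{G}_{H^m}\lesssim A^{2m-1}$. Since $\bfB_*=0$ on $K$,
\begin{equation}\label{eq:bgB}
\nrm{\kappa G}_{H^m}\lesssim A^{-1},\qquad\nrm{\bgB}_{H^m}\lesssim1,\qquad\bgB=\kappa Z\quad\text{on }\{y\in D_1\}.
\end{equation}

\subsection{Mixing estimates}
Fix a nonzero real function $a\in C_c^\infty(D_0)$. Fix a real $\chi\in C_c^\infty(I_1)$ with mean value $1$ on $\bbT$, and $\alpha\in C^\infty(\bbT)$ with $\alpha'=1-\chi$. For $k$ in $\Lambda=\bbZ^2\cap[\lmb,2\lmb]^2$, define
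\[
\rho=a(Y)e^{ik\cdot Y},\qquad\tilde\rho=\frac{\rho}{2Y_1},\qquad f=\alpha\tilde\rho Z.
\]
For large $A$ these are smooth and compactly supported in $\{y\in D_1\}$. By \eqref{eq:Z},
\begin{equation}\label{eq:invariant}
Z\cdot\nb\rho=Z\cdot\nb\tilde\rho=0,\qquad\nb\cdot f=\alpha'\tilde\rho.
\end{equation}
By \eqref{eq:Y} and $|\nb Z|\lesssim A\le\lmb$, we also have
\begin{equation}\label{eq:rho}
\nrm{\rho}_{W^{l,\infty}}+\nrm{\tilde\rho}_{W^{l,\infty}}\lesssim N^l\quad(l=0,1,2),\qquad\nrm{f}_{W^{1,\infty}}\lesssim N.
\end{equation}

We need two properties of $\rho$. The first is that, for a suitable $k$, the shears do not send much of $\rho$ to frequencies far below $\lmb$.

\begin{lemma}\label{lem:lowfreq}
There is $k\in\Lambda$ for which $\nrm{f}_{\dot H^{-1}}+\nrm{\alpha'\tilde\rho}_{\dot H^{-1}}\lesssim\gamma$.
\end{lemma}

\begin{proof}
The Cartesian components of $f$ and the function $\alpha'\tilde\rho$ all have the form $g_k=g\,e^{ik\cdot Y}$. Here $g$ is independent of $k$, satisfies $|g|\lesssim1$, and vanishes unless $Y\in D_0$. Let $\hat g_k(\tht,\xi)$ be the Fourier transform in $y$. After the area-preserving change of variables $y'=Y(\tht,y)$, it is the integral of $e^{ik\cdot y'}$ against a bounded function that is supported in $D_0$ and independent of $k$. Since $D_0$ lies in a period square, Bessel's inequality gives $\sum_k|\hat g_k(\tht,\xi)|^2\lesssim1$, uniformly in $\tht$ and $\xi$. Splitting the frequencies at $|\xi|=\lmb$, we obtain
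\[
\sum_{k\in\Lambda}\nrm{g_k}_{L^2_\tht H^{-1}_y}^2\lesssim\int_{|\xi|\le\lmb}\frac{\mathrm d\xi}{1+|\xi|^2}+\lmb^{-2}\sum_{k\in\Lambda}\nrm{g_k}_{L^2}^2\lesssim\log\lmb.
\]
As $\#\Lambda\gtrsim\lmb^2$, some $k$ satisfies $\nrm{g_k}_{L^2_\tht H^{-1}_y}\lesssim\gamma$ for all four functions. For $\psi\in C_c^\infty(\bbR^3)$, Sobolev's inequality then gives
\[
|\brk{g_k,\psi}|=|\brk{g_k,\zeta\psi}|\lesssim\gamma\nrm{\zeta\psi}_{H^1}\lesssim\gamma\nrm{\nb\psi}_{L^2}.\qedhere
\]
\end{proof}

We fix such a $k$. The second property is that, over the arc $I_1$, most of $\rho$ lies at frequencies $\gtrsim N$.

\begin{lemma}\label{lem:highfreq}
Let $0<\eta<1$. If $A$ is large depending on $\eta$, then every vector field $h\in L^2(\calT)\cap W^{1,1}(\calT)$ satisfies
\[
|\brk{h,\chi\rho\nb\tht}|\le C\eta^{1/2}\nrm{h}_{L^2(\calT)}+C_\eta N^{-1}\nrm{h}_{W^{1,1}(\calT)},
\]
where $C$ is independent of $\eta$.
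\end{lemma}

\begin{proof}
On the support of $\chi$ we have $Y=F_1\circ\dots\circ F_n$. Put $\xi=\nb_y(k\cdot Y)$. Let $c_i(y)$ be the function $\cos(A^2y_2)$ for odd $i$, or $\cos(A^2y_1)$ for even $i$, evaluated at the point $F_{i+1}\circ\dots\circ F_n(y)$. Let $E_i=e_1e_2^\top$ for odd $i$ and $E_i=e_2e_1^\top$ for even $i$. Then
\[
D_yY=(I+Ac_1E_1)\cdots(I+Ac_nE_n)=A^nc_1\cdots c_n\,E_1\cdots E_n+O(A^{n-1}).
\]
Since $|k^\top E_1\cdots E_n|=k_1\ge\lmb$, it follows that $|\xi|\ge N(|c_1\cdots c_n|-CA^{-1})$. The maps $F_i$ preserve area, so the set of $y\in D_1$ with $|c_i(y)|<\eta$ for some $i$ has measure $O(\eta)$. Outside this set, $|\xi|\ge\frac12\eta^nN$ for large $A$. Define
\[
\omega=\frac{\xi}{|\xi|^2+\eta^{2n+2}N^2}.
\]
Then $0\le1-\omega\cdot\xi\le1$ everywhere, and $1-\omega\cdot\xi\le4\eta^2$ outside the exceptional set. By \eqref{eq:Y},
\[
|\omega|\le C_\eta N^{-1},\qquad|\nb_y\omega|\le C_\eta N^{-2}|\nb_y\xi|\le C_\eta A\lmb^{-1},\qquad|\omega\cdot\nb_y(a(Y))|\le C_\eta\lmb^{-1}.
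\]
Now write
\[
\rho=-i\nb_y\cdot(\rho\,\omega)+(1-\omega\cdot\xi)\rho+ie^{ik\cdot Y}\nb_y\cdot(a(Y)\omega).
\]
The last two terms have $L^2_y$ norm at most $C\eta^{1/2}+C_\eta A\lmb^{-1}$. This is $\lesssim\eta^{1/2}$ for large $A$, because $\lmb\ge A^2$. We multiply by $\chi\,(h\cdot\nb\tht)$, integrate over $\calT$, and integrate by parts in $y$ in the first term. This proves the lemma.
\end{proof}

\subsection{The test fields}
Define
\[
\phi_0=\rho\nb\tht,\qquad\phi_1=\nb\times(-\Delta)^{-1}f,\qquad j_0=\nb\times\phi_0,\qquad j_1=\nb\times\phi_1.
\]
Both $\phi_0$ and $\phi_1$ belong to $H^\infty$.

\begin{lemma}\label{lem:test}
We have
\begin{equation}\label{eq:phi0}
\bbP(\bgB\times j_0)=0,\qquad[\bgB,j_0]=0,\qquad\nrm{\phi_0}_{L^2}\lesssim1,\qquad\nrm{j_0}_{W^{1,\infty}}\lesssim N^2,
\end{equation}
as well as
\begin{gather}
\nrm{\phi_1}_{L^2}+\nrm{\bgB\times j_1}_{L^2}\lesssim\gamma,\qquad\nrm{j_1}_{W^{1,\infty}}\lesssim N,\label{eq:phi1}\\
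[\bgB,j_1]=\kappa\,\bbP\big((1-\chi)\phi_0\big)+O_{L^2}(\kappa A^{-1}+\gamma).\label{eq:range}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:bgB}, \eqref{eq:Z} and \eqref{eq:invariant},
\[
\bgB\times j_0=\kappa Z\times(\nb\rho\times\nb\tht)=\kappa\big((Z\cdot\nb\tht)\nb\rho-(Z\cdot\nb\rho)\nb\tht\big)=\kappa\nb\rho.
\]
Together with \eqref{eq:curl-cross} and \eqref{eq:rho}, this gives \eqref{eq:phi0}.

Next, by \eqref{eq:invariant}, $j_1=f+\nb\pi$ with $\pi=(-\Delta)^{-1}(\alpha'\tilde\rho)$. Lemma~\ref{lem:lowfreq} gives $\nrm{\phi_1}_{L^2}+\nrm{\nb\pi}_{L^2}\lesssim\gamma$. Since $f$ is parallel to $\bgB$, we have $\bgB\times j_1=\bgB\times\nb\pi=O_{L^2}(\gamma)$. The kernel of $\nb(-\Delta)^{-1}$ is locally integrable and bounded at infinity, and $\tilde\rho$ is supported in $\calT$. Hence $\nrm{\nb\pi}_{W^{1,\infty}}\lesssim\nrm{\alpha'\tilde\rho}_{W^{1,\infty}}\lesssim N$. With \eqref{eq:rho}, this proves \eqref{eq:phi1}.

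Finally, we compute
\[
[\bgB,f]=\kappa\alpha'\tilde\rho Z,\qquad[\bgB,\nb\pi]=\nb(\bgB\cdot\nb\pi)-(D\bgB+D\bgB^\top)\nb\pi.
\]
The field $[\bgB,j_1]$ is divergence-free by \eqref{eq:curl-cross}, and $\nrm{\bgB}_{W^{1,\infty}}\lesssim1$. Applying $\bbP$, we get $[\bgB,j_1]=\kappa\bbP(\alpha'\tilde\rho Z)+O_{L^2}(\gamma)$. Since $\nb\tht=(2y_1)^{-1}\rd_\tht$, the first bound in \eqref{eq:Y} gives $\tilde\rho Z=\phi_0+O_{L^2}(A^{-1})$. As $\alpha'=1-\chi$, this proves \eqref{eq:range}.
\end{proof}

\subsection{Choice of initial data}
Fix a nonzero $\chi_0\in C_c^\infty(I_0)$ with $\chi_0\ge0$, and define
\[
\psi=k_1^{-1}\chi_0(\tht)a(y)\sin(k\cdot y),\qquad b_0=\eps\big((\rd_{y_1}\psi)\rd_\tht-(\rd_\tht\psi)\rd_{y_1}\big).
\]
Then $b_0\in C_c^\infty(\calT)$ is real and divergence-free, with $\nrm{b_0}_{L^2}\lesssim\eps$ and $\nrm{b_0}_{H^s}\lesssim\eps\lmb^s=A^{-1}$. Since $Y=y$ for $\tht\in I_0$,
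\begin{equation}\label{eq:initial}
\brk{b_0,\phi_0}=\eps\iint a(y)e^{ik\cdot y}\rd_{y_1}\psi\ud y\ud\tht=\eps\big(c_0+O(\lmb^{-1})\big),\qquad c_0:=\frac12\iint\chi_0a^2\ud y\ud\tht>0.
\end{equation}
We take
\[
\bfB'=\kappa G+b_0,\qquad\eps_0=\eps/A.
\]
Since $m\ge s$, \eqref{eq:bgB} gives $\nrm{\bfB'}_{H^s}\lesssim A^{-1}$. Thus $\nrm{\bfB'}_{H^s}<1/M$ and $T\le1/M$ for large $A$.

\subsection{Growth of Sobolev norms}
Let $\bfU$ be an admissible weak solution as in Theorem~\ref{thm:inflation}. Proposition~\ref{prop:gee} applies on $[0,T]$ with $\bfU_0=(\bfu_*,\bgB)$ and with $E$ independent of $A$. Let $b$ and $\beta$ be as there, so that $\beta(0)=b_0+O_{L^2}(\eps/A)$.

\medskip\noindent\emph{Step 1: a conserved pairing.} We apply \eqref{eq:gee} to $\phi_0$. By \eqref{eq:phi0}, \eqref{eq:initial} and \eqref{eq:small},
\begin{equation}\label{eq:step1}
\brk{\beta(t),\phi_0}=\eps\big(c_0+O(A^{-1}+\eps N^2T+T)\big)=\eps(c_0+o(1)),
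\end{equation}
uniformly for $t\in[0,T]$.

\medskip\noindent\emph{Step 2: averaging in time.} We apply \eqref{eq:gee} to $\phi_1$ with $t=T$. By \eqref{eq:L2}, \eqref{eq:phi1} and the bound $\nrm{[\bgB,j_1]}_{L^2}\lesssim\kappa+\gamma$ from \eqref{eq:range},
\[
\Big|\int_0^T\brk{\beta,[\bgB,j_1]}\ud t\Big|\lesssim\eps\gamma+\eps T(\kappa T+\gamma+\eps N).
\]
We insert \eqref{eq:range}, use that $\beta$ is divergence-free, and divide by $\kappa T$. By \eqref{eq:small},
\begin{equation}\label{eq:step2}
\Big|\frac1T\int_0^T\brk{\beta,(1-\chi)\phi_0}\ud t\Big|\lesssim\eps\Big(\frac{\gamma}{\kappa T}+T+\frac{\eps N}{\kappa}+\frac1A\Big)=o(\eps).
\end{equation}

\medskip\noindent\emph{Step 3: transfer to frequency $N$.} By \eqref{eq:step1} and \eqref{eq:step2}, for large $A$,
\[
\frac1T\int_0^T|\brk{\beta,\chi\rho\nb\tht}|\ud t\ge\frac{c_0\eps}2.
\]
We may assume that $\nrm{\bfB}_{\calX}<\infty$, so that $b(t)\in W^{1,1}(K)$ for almost every $t$. For large $A$ and $t\le T$ we have $\Phi_t(\calT)\subset K$, and hence $\nrm{\beta}_{W^{1,1}(\calT)}\lesssim\nrm{b}_{W^{1,1}(K)}$. Fix $\eta$ so small that the first term in Lemma~\ref{lem:highfreq}, for $h=\beta(t)$, is at most $c_0\eps/4$. This is possible by \eqref{eq:L2}. Since also $\nrm{b}_{L^1(K)}\lesssim\eps$ and $N\to\infty$, we conclude that
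\begin{equation}\label{eq:key}
\frac1T\int_0^T\nrm{\nb b}_{L^1(K)}\ud t\gtrsim\eps N.
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.} In case (1), interpolation and \eqref{eq:L2} give $\nrm{\nb b}_{L^1(K)}\lesssim\eps^{1-1/\sigma}\nrm{b}_{H^\sigma}^{1/\sigma}$. So \eqref{eq:key} implies
\[
\nrm{b}_{L^\infty_t([0,T];H^\sigma)}\gtrsim\eps N^\sigma.
\]
In case (2), we use the standard inequality \cite[Theorem 5.2]{AF}
\[
\nrm{\nb b}_{L^1(K)}\lesssim\ell\nrm{\nb^2b}_{L^1(K)}+\ell^{-1}\nrm{b}_{L^1(K)}\qquad(0<\ell\le1).
\]
We take $\ell=C_1/N$, with $C_1$ a constant large enough that the last term is absorbed by the right side of \eqref{eq:key}. This gives $T^{-1}\int_0^T\nrm{\nb^2b}_{L^1(K)}\ud t\gtrsim\eps N^2$, and H\"older's inequality yields
\[
\nrm{\nb^2b}_{L^p([0,T]\times K)}\gtrsim\eps N^2T^{1/p}.
\]
In both cases the lower bound tends to infinity by \eqref{eq:large}, while the corresponding norm of $\oB=\bfB-b$ stays bounded by \eqref{eq:taylor}. Hence $\nrm{\bfB}_{\calX}>M$ once $A$ is sufficiently large. \qed

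\section{Norm inflation for \texorpdfstring{$0<s\le1$}{0<s<=1}}\label{sec:low}

It remains to prove case (1) of Theorem~\ref{thm:inflation} for $0<s\le1$. Again $K$ is centered at the origin.

\subsection{Exact solutions of \eqref{eq:emhd}}
For $\bfB=\Pi(t,r,z)\rd_\tht$ we have $\bfB\cdot\nb\bfB=-\Pi^2\nb(r^2/2)$, whose curl is $-\rd_z(\Pi^2)\rd_\tht$. So, as observed in \cite{CW}, $\bfB$ solves \eqref{eq:emhd} exactly when
\begin{equation}\label{eq:burgers}
\rd_t\Pi=2\Pi\rd_z\Pi.
\end{equation}

\begin{lemma}\label{lem:burgers}
Let $0<s\le1$ and $M_1>0$. There is a smooth solution $G$ to \eqref{eq:emhd}, with compact support in $[0,t_*]\times\bbR^3$ for some $t_*>0$, such that $\nrm{G(t_*)}_{\dot H^s}>M_1\nrm{G(0)}_{\dot H^s}>0$.
\end{lemma}

\begin{proof}
Choose $P_0\in C_c^\infty(\bbR)$ with $P_0'\le\frac12$ everywhere and $P_0'=\frac12$ on an interval. The solution $P(t,z)$ of \eqref{eq:burgers} with data $P_0$ is given by $P(t,z_0-2tP_0(z_0))=P_0(z_0)$. It is smooth and compactly supported in $z$ for $0\le t<1$, and
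\[
\nrm{\rd_zP(t)}_{L^2}^2=\int\frac{P_0'(z_0)^2}{1-2tP_0'(z_0)}\ud z_0\to\infty\qquad\text{as }t\to1.
\]
Let $\zeta\in C_c^\infty((0,\infty);[0,1])$ equal $1$ on an interval. Then $G^0=\zeta(r)P(\zeta(r)t,z)\rd_\tht$ solves \eqref{eq:emhd} for $0\le t<1$. Fix $t_*<1$ such that $\nrm{\rd_zG^0(t_*)}_{L^2}>M_1\nrm{\rd_zG^0(0)}_{L^2}$.

In \eqref{eq:burgers} the variable $r$ is only a parameter. Hence for every $L\ge1$,
\[
G(t,x)=G^0\big(t,\,x+L^{-s/2}\sin(Lr)e_z\big)
\]
also solves \eqref{eq:emhd}. By Taylor's formula, for $t\in[0,t_*]$,
\[
G=G^0+L^{-s/2}\sin(Lr)\,\rd_zG^0+\mathcal R,\qquad\nrm{\mathcal R}_{H^l}\lesssim L^{l-s}\quad(l=0,1).
\]
In particular, $G^0$ and $\mathcal R$ are bounded in $\dot H^s$ as $L\to\infty$. For $F\in C_c^\infty(\{r>0\})$, the Riemann--Lebesgue lemma and $|\nb r|=1$ give
\[
\lim_{L\to\infty}L^{-l}\nrm{\sin(Lr)F}_{\dot H^l}=2^{-1/2}\nrm{F}_{L^2}\qquad(l=0,1,2).
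\]
The same limit holds for $l=s$. Indeed, the upper bound follows by interpolating $\dot H^s$ between $L^2$ and $\dot H^1$, and the lower bound by interpolating $\dot H^1$ between $\dot H^s$ and $\dot H^2$. Therefore $L^{-s/2}\nrm{G(t)}_{\dot H^s}\to2^{-1/2}\nrm{\rd_zG^0(t)}_{L^2}$ for $t=0$ and $t=t_*$. It suffices to take $L$ large.
\end{proof}

\subsection{Rescaling and stability}
If $G$ solves \eqref{eq:emhd}, so does $cG(ct,x)$ for $c>0$. By Lemma~\ref{lem:burgers}, we may therefore fix $G$ and $t_*$ with
\[
\nrm{G(0)}_{\dot H^s}<\frac1{2M},\qquad\nrm{G(t_*)}_{\dot H^s}>M+1+\nrm{\bfB_*}_{\dot H^s}.
\]
For $\mu\gg1$, the field
\[
G_\mu(t,x)=\mu^{\frac32-s}G(\mu^{\frac72-s}t,\mu x),\qquad0\le t\le T:=t_*\mu^{s-\frac72},
\]
solves \eqref{eq:emhd} and is supported in $K$. The rescaling preserves the $\dot H^s$ norm. With constants independent of $\mu$ and of $\nu\in[0,M]$,
\[
\nrm{\nb^lG_\mu}_{L^2}\lesssim\mu^{l-s},\qquad\nrm{\nb^lG_\mu}_{L^\infty}\lesssim\mu^{l+\frac32-s}\qquad(l=0,1,2).
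\]
We take $\bfB'=G_\mu(0)$ and $\eps_0=\mu^{-1-s}$. For large $\mu$ we have $\nrm{\bfB'}_{H^s}<1/M$ and $T\le1/M$.

We apply Lemma~\ref{lem:stability} with $\oU=(\bfu_*,\bfB_*+G_\mu)$. Since $G_\mu$ and $\bfB_*$ have disjoint supports,
\[
R=-\calF(\bfu_*,\bfB_*)-\big(\bbP(G_\mu\cdot\nb G_\mu),\ \nb\times(\bfu_*\times G_\mu)\big),
\]
and the second term is absent for \eqref{eq:emhd}. As $s\le1$,
\[
\int_0^T\nrm{R}_{L^2}\ud t\lesssim T\big(1+\mu^{\frac52-2s}+\mu^{1-s}\big)\lesssim\mu^{-1-s},\qquad\int_0^T\nrm{\oU}_*\ud t\lesssim T\mu^{\frac72-s}\lesssim1.
\]
Thus every solution as in Theorem~\ref{thm:inflation} satisfies $\nrm{\bfB(T)-\bfB_*-G_\mu(T)}_{L^2}\lesssim\mu^{-1-s}$. Let $P_{\le a}$ denote the Fourier projection onto $\{|\xi|\le a\}$. Then
\[
\nrm{\bfB(T)-\bfB_*}_{\dot H^s}\ge\nrm{P_{\le\mu^{3/2}}G_\mu(T)}_{\dot H^s}-C\mu^{\frac32s}\mu^{-1-s}\ge\nrm{P_{\le\mu^{1/2}}G(t_*)}_{\dot H^s}-C\mu^{-\frac12}.
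\]
The right side tends to $\nrm{G(t_*)}_{\dot H^s}$ as $\mu\to\infty$. Hence $\nrm{\bfB(T)}_{H^s}>M$ for large $\mu$, and the proof of Theorem~\ref{thm:inflation} is complete. \qed

\section{Nonexistence}\label{sec:nonexist}

We now prove Theorem~\ref{thm:generic}. Consider the following countable family of quantities $\nrm{\cdot}_{\calX_M}$, each depending on $M\in\bbN$:
\begin{itemize}
\item if $s\le1$, the norm of $L^\infty_t([0,1/M];H^s)$;
\item if $1<s<\infty$, the norm of $L^\infty_t([0,1/M];H^\sigma)$, for each rational $\sigma>\frac{2s}{s+1}$;
\item for each rational $p>1$, the supremum of $\nrm{\nb^2\bfB}_{L^p([0,1/M]\times K)}$ over all balls $K\subset\Omega$ of volume at most $1$.
\end{itemize}
For each of them, let $\mathcal O(\calX_M)$ be the interior of the set of $\bfB_0\in\calH^s(\Omega)$ with the following property: every admissible weak solution on $[0,1/M]$, to \eqref{eq:emhd} with data $\bfB_0$ or to \eqref{eq:hall} with data $(\bfu_0,\bfB_0)$ and $0\le\nu\le M$, satisfies $\nrm{\bfB}_{\calX_M}>M$.

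We claim that $\mathcal O(\calX_M)$ is dense. Let $\mathcal V\subset\calH^s(\Omega)$ be nonempty and open. It contains a divergence-free field $\bfB_*\in C_c^\infty(\Omega)$. It also contains every element of $\calH^s(\Omega)$ within $H^{s'}$-distance $1/M'$ of $\bfB_*$, for some $M'\ge M$ and some finite $s'$, with $s'=s$ if $s<\infty$. The support of $\bfB_*$ is a compact subset of $\Omega$, so $\bfB_*$ vanishes on some ball $K\subset\Omega$ of volume at most $1$. We apply Theorem~\ref{thm:inflation} with $s'$, $M'$ and $\bfu_*=\bfu_0$. It gives $\bfB'$ with $\bfB_*+\bfB'\in\mathcal V$, and shows that the property above holds on an $L^2$-neighborhood of $\bfB_*+\bfB'$. Since $\calH^s(\Omega)$ embeds continuously into $L^2$, we get $\bfB_*+\bfB'\in\mathcal O(\calX_M)$. This proves the claim.

By Baire's theorem, the intersection of all the sets $\mathcal O(\calX_M)$ is residual and dense. Let $\bfB_0$ belong to it. Suppose that an admissible weak solution on some $[0,\delta]$ violates one of the conclusions of Theorem~\ref{thm:generic}. Decrease $\sigma$ or $p$ to a rational number in the permitted range; in the case of $p$, use H\"older's inequality on $[0,1/M]\times K$, which has measure at most $1$. Then one of the quantities $\nrm{\bfB}_{\calX_M}$ is bounded independently of $M\ge1/\delta$. Choosing $M$ larger than this bound and than $\nu$ contradicts $\bfB_0\in\mathcal O(\calX_M)$. \qed

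\end{document}
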